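\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Riemann-Roch theorems without good filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a symbol class in topological $K$-theory to every microlocally exact
complex of differential operators with smooth coefficients, assuming nothing
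about principal symbols, and prove the index formula for it. The formula is
deduced from a theorem about arbitrary star products on Poisson manifolds: an
idempotent with poles in the deformation parameter still has an integral symbol
class, and this class determines its pairing with all cyclic cocycles.
\end{abstract}

\maketitle

\section{Introduction}
We begin by recalling how filtrations enter the index theorems of \cite{AS},
\cite{SS} and \cite{BNT}, in the case of a closed real manifold.

\subsection{The index theory for elliptic complexes}
Let $X$ be a closed $C^\infty$ manifold of dimension $n$. By an {\em operator}
we mean a classical pseudodifferential operator of integer order, for example a
differential operator with $C^\infty$ coefficients. Consider a complex of
operators between complex vector bundles,
\[
E^\bullet:\qquad 0\to C^\infty(E^0)\xrightarrow{d}C^\infty(E^1)\xrightarrow{d}
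\cdots\xrightarrow{d}C^\infty(E^N)\to 0\ .
\]
Call it {\em elliptic} if there are operators
$h:C^\infty(E^i)\to C^\infty(E^{i-1})$, of any orders, such that $dh+hd-1$ is
smoothing. This is the notion used for $\cD$-modules: the microlocalized complex
is exact off the zero section. An elliptic complex has finite dimensional
cohomology, hence an Euler characteristic $\chi(E^\bullet)$.

A symbol class which computes $\chi(E^\bullet)$ is classically available in two
cases.
\begin{itemize}
\item The complex of principal symbols is exact, possibly after one assigns
weights to summands of the $E^i$ as in \cite{DN}. This is the setting of
\cite{AB} and \cite{AS}.
\item The operators are differential with real analytic coefficients. The
symbol is then supplied by good filtrations. This is the setting of \cite{BM}
and \cite{SS}; the Riemann-Roch formula conjectured in \cite{SS} was proved by
Bressler, Nest and Tsygan \cite{BNT}.
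\end{itemize}

The first condition is not intrinsic. Let $\Delta$ be a Laplacian, and let
$f_+,f_-$ be smooth functions with $f_+f_-=0$ whose supports touch. Then
\[
\begin{pmatrix}\Delta&f_+\Delta^2\\ f_-\Delta^2&\Delta\end{pmatrix}=
\begin{pmatrix}1&f_+\Delta\\ 0&1\end{pmatrix}
\begin{pmatrix}1&0\\ f_-\Delta&1\end{pmatrix}\Delta
\]
is elliptic, but near a common point of the supports no weighting of its rows
and columns gives an invertible principal symbol. The second approach rests on
the coherence of the sheaf of differential operators, which fails for smooth
coefficients.

\subsection{The Riemann-Roch formula with poles}
We show that neither hypothesis is needed. Below, $K^0_c$ denotes complex
topological $K$-theory with compact supports.

\begin{thm}\label{thm:index}
Every elliptic complex has a symbol class $\sigma(E^\bullet)\in K^0_c(T^*X)$,
constructed from the full symbol of $d$. It equals the class of the principal
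symbol complex whenever the latter is exact for some choice of weights. With
the orientation conventions of \cite{AS},
\[
\chi(E^\bullet)=(-1)^n\int_{T^*X}ch(\sigma(E^\bullet))\smile Td(TX\otimes\bbC)\ .
\]
\end{thm}

Theorem \ref{thm:index} follows from the main result of the paper, Theorem
\ref{thm:main}. The next paragraphs explain that result and its proof
informally.

\subsubsection{}
The substitution $\xi\mapsto\xi/\hbar$ turns a full symbol into a section of
$\cA[\hbar^{-1}]$, where $\cA$ is a deformation quantization of $T^*X$. Through
the Rees construction, a good filtration gives a lattice, that is, a model over
$\cA$. Without one, an elliptic complex gives only a $K$-theory class over
$\cA[\hbar^{-1}]$, represented by idempotents with poles at $\hbar=0$.

\subsubsection{}
For a quantization $\cA$ of a symplectic manifold $M$ with characteristic class
$\theta$, the algebraic index theorem (\cite{F}, \cite{NT1}) reads
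\begin{equation}\label{eq:AIT}
\Tr(x)=\int_M ch(\sigma(x))\smile\widehat A(TM)\smile e^\theta\ .
\end{equation}
Here $x$ is a compactly supported $K$-theory class over $\cA$, and $\sigma(x)$
is its value at $\hbar=0$. When $x$ has poles the left hand side is still
defined, while the right hand side is not. Theorem \ref{thm:main} extends
$\sigma$ to such classes, for every star product on every Poisson manifold, in
such a way that \eqref{eq:AIT} and its analogues for all cyclic cocycles
remain true.

\subsubsection{}
This is not a formal property of deformations. Consider the quantization of the
quadric cone by the quotient of $U_\hbar(\mathfrak{sl}_2)$ in which the Casimir
element equals $\hbar^2(\lambda^2-1)$, with $\lambda$ irrational. Its normalized
trace reduces modulo $\hbar$ to evaluation at the vertex. So the trace of an
idempotent without poles has an integer constant term. The two idempotents which
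define the translation functors have simple poles, and their traces are
$1\pm\lambda^{-1}$.

The rigidity of periodic cyclic homology, on which the proof of \eqref{eq:AIT}
in \cite{BNT} is based, does not apply directly either. It produces cochains
whose degree grows with the order in $\hbar$, and such a series need not
converge on an idempotent with poles.

\subsubsection{}
Poles cause no difficulty for a {\em constant} family. For any algebra $B$, a
class over $B((t))$ comes from $B[t,t^{-1}]$ and can be evaluated at $t=1$. We
reduce to this case by two homomorphisms,
\[
\cA[\hbar^{-1}]\to\cD((\hbar))\ ,\qquad\cD\to(C^\infty(M)\otimes A)((t))\ ,
\]
where $\cD$ is the algebra of differential operators on $M$ and $A$ is a
polynomial Weyl algebra. The first is left multiplication. The second is Taylor
expansion followed by rescaling. The factor $A$ is then removed by a theorem of
Corti\~nas and Thom, and this is the source of integrality.

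The same homomorphisms lift cyclic cocycles from $C^\infty(M)$ to $\cA$, raising
the degree by a fixed amount. Every cocycle of $\cA$ can therefore be expanded
in lifted cocycles of one fixed degree. That expansion does converge in the
presence of poles.

\subsection{Earlier work and scope}
The invariance of $K_0$ under formal deformation is recalled in \cite{R}. On
complex manifolds the symbol of a module over $\cA[\hbar^{-1}]$ is defined by
means of coherent lattices \cite{KS}. Weight-free ellipticity for analytic
systems is studied in \cite{SK}. Our rescaled Taylor expansion is a variant of
Fedosov's extended Weyl algebra \cite{F}. That the Weyl algebra is invisible to
$K$-theory is due to Quillen \cite{Q} over regular rings and to Cuntz \cite{Cu}
in the locally convex setting; we obtain the version we need from \cite{CT}. The
comparison of formal and analytic indices follows \cite{F} and \cite{NT3}.

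We remove a hypothesis from the known index theorems, and use those theorems as
input. The result falls short of a theory of elliptic pairs with smooth
coefficients, since no constructible sheaves or boundaries are treated. We also
do not compute the whole group $K_0(\cA[\hbar^{-1}])$, which is larger than
$K_0(\cA)$ in general (Proposition \ref{prop:new}).

\section{Symbol classes and cyclic cocycles}\label{sec:tools}
This section contains the constructions used in the proof of Theorem
\ref{thm:main}. Algebras are over $\bbC$ and need not be unital, and tensor
products are algebraic. Throughout, $M$ is a second countable $C^\infty$
manifold. Conventions and quoted results are collected in Section
\ref{sec:app}.

\subsection{Specialization of Laurent series}
\begin{prop}\label{prop:laurent}
For every algebra $B$ the map $K_0(B[t,t^{-1}])\to K_0(B((t)))$ is onto. Its
kernel consists of the images of the classes $z\in K_0(B[t])$ with $z(0)=0$. It
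has a section $\ell$, natural in $B$, which sends the image of
$x\in K_0(B[[t]])$ to the constant class $x(0)$.
\end{prop}
\begin{proof}
Since $K_0$ is split exact, we may assume $B$ unital. The element $t$ is a
central non-zero-divisor, and $B[t]/t^k=B[[t]]/t^k$ for all $k$. Karoubi's
theorem (\cite{W}, V.7.5) gives the exact sequence
\begin{multline*}
K_0(B[t])\to K_0(B[[t]])\oplus K_0(B[t,t^{-1}])\to K_0(B((t)))\\
\to K_{-1}(B[t])\to K_{-1}(B[[t]])\oplus K_{-1}(B[t,t^{-1}])\ .
\end{multline*}
The last map is injective by the fundamental theorem of Bass (\cite{W}, III.4).
Also $K_0(B[[t]])=K_0(B)$, by lifting of idempotents. The first two assertions
follow. The fundamental theorem further gives a natural decomposition
\[
K_0(B[t,t^{-1}])=K_0(B)\oplus K_{-1}(B)\oplus N_+\oplus N_-\ ,
\]
where $N_\pm=\ker(K_0(B[t^{\pm1}])\to K_0(B))$ refers to the polynomial ring in
the single variable $t$, respectively $t^{-1}$. The kernel found above is $N_+$.
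Let $\ell$ be the section with values in the sum of the other three summands.
\end{proof}

Define $\spe:K_0(B((t)))\to K_0(B)$ by $\spe(x)=\ell(x)\vert_{t=1}$. A cyclic
cocycle $\phi$ of $B$ extends coefficientwise to a $\bbC((t))$-multilinear
cyclic cocycle $\phi_t$ of $B((t))$.

\begin{lemma}\label{lemma:sp}
If $\phi$ has even degree, then $\pair{\phi_t}{x}=\pair{\phi}{\spe(x)}$ for all
$x\in K_0(B((t)))$.
\end{lemma}
\begin{proof}
We have $\pair{\phi_t}{x}=\pair{\phi_t}{\ell(x)}$. This is a Laurent polynomial,
and its value at $c\in\bbC^\times$ is $\pair{\phi}{\ell(x)\vert_{t=c}}$. It is
constant by the homotopy invariance of the pairing.
\end{proof}

\subsection{Functions with values in the Weyl algebra}
Let $A=A_m$ be the algebra of polynomial differential operators on $\bbC^m$,
with generators $q_i$ and $p_i=\partial/\partial q_i$.

\begin{prop}\label{prop:weyl}
For every locally compact Hausdorff space $Y$, the map
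$K^0_c(Y)=K_0(C_0(Y))\to K_0(C_0(Y)\otimes A)$ is an isomorphism.
\end{prop}
\begin{proof}
For a commutative unital algebra $R$, let $F(R)$ be the cofiber of the map of
non-connective $K$-theory spectra $K(R)\to K(R\otimes A)$. Extend $F$ to
non-unital algebras by unitalization. We check the hypotheses of Theorem
\ref{thm:CT}.

The functor $F$ preserves finite products and filtered colimits. If $R$ is
smooth, the filtration by degree in $p,q$ has degree zero part $R$ and regular
noetherian associated graded ring $R[q,p]$. Hence $F(R)\simeq0$ by \cite{Q},
\S6, Theorem 7.

It remains to check excision. A $C^*$-algebra $I$ has the triple factorization
property (\cite{SW}, Proposition 10.2): finitely many elements $a_i$ can be
written $a_i=b_icd$, where $c$ and $cd$ have the same left annihilator. The
algebra $I\otimes A$ inherits this property; factor the coefficients with
respect to a basis of $A$, and use $c\otimes1$ and $d\otimes1$. Algebras with
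this property satisfy excision in $K$-theory (\cite{SW}, Theorem C).
\end{proof}

Let $\kappa$ denote the inverse of this isomorphism. It is natural for proper
maps. We use the same letter for the induced map
$K_0(C^\infty_c(M)\otimes A)\to K^0_c(M)$.

The equivalences of idempotents furnished by Proposition \ref{prop:weyl} are
only continuous, and we cannot assume that they can be smoothed. The next lemma
replaces smoothing. Write $M^+$ for the one-point compactification of $M$.

\begin{lemma}\label{lemma:dR}
Let $R\subset R'\subset C(M^+)$ be finitely generated unital algebras with
$R\subset\bbC+C^\infty_c(M)$. Suppose that $c\in HP_0(R)$ maps to zero in
$HP_0(R')$. Then $c$ pairs to zero with every continuous cyclic cocycle of
$C^\infty_c(M)$ of even degree.
\end{lemma}
\begin{proof}
Write $R=P/I$ with $P=\bbC[z_1,\dots,z_r]$, and let $V\subset\bbC^r$ be the zero
set of $I$. Evaluation gives a continuous map $f:M^+\to V$. By \ref{app:FT},
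$c$ defines a class $[c]\in H^{even}(V;\bbC)$. Since $f$ factors through the
complex points of $\operatorname{Spec}R'$, we have $f^*[c]=0$.

Let $\Omega^\bullet_+$ be the sheaf on $M^+$ of smooth forms which, near
$\infty$, are constant functions. It is a fine resolution of $\bbC$. As a map to
$\bbC^r$, $f$ is smooth on $M$ and constant near $\infty$, and $f^*I=0$.
Pull-back of forms therefore extends to a morphism
$f^{-1}\widehat\Omega^\bullet\to\Omega^\bullet_+$ of resolutions of $\bbC$, where
$\widehat\Omega^\bullet$ is the holomorphic de Rham complex completed along $I$.
By the naturality of the Hochschild-Kostant-Rosenberg map $\mu$, the class
$f^*[c]$ is represented by the form $\mu(c)\in\Omega^{even}_+(M^+)$.

Thus $\mu(c)$ is the differential of a compactly supported form on $M$, and it
pairs to zero with all closed currents. By \ref{app:smooth} these account for
all continuous cyclic cocycles.
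\end{proof}

Fix a cyclic $2m$-cocycle $\tau$ of $A$ with $\tau(1,\dots,1)\neq0$; see
\ref{app:weyl}. For a continuous cyclic cocycle $\phi$ of $C^\infty_c(M)$, let
$\phi^\tau$ be the cup product $\phi\#\tau$ on $C^\infty_c(M)\otimes A$,
normalized so that it restricts to $S^m\phi$ on $C^\infty_c(M)\otimes1$.

\begin{prop}\label{prop:kappa}
If $\phi$ has even degree, then $\pair{\phi^\tau}{y}=\pair{\phi}{\kappa(y)}$ for
all $y\in K_0(C^\infty_c(M)\otimes A)$.
\end{prop}
\begin{proof}
The equality holds for classes which come from $K_0(C^\infty_c(M))=K^0_c(M)$.
Subtracting such a class, we may assume that $\kappa(y)=0$. Since $K_0$ commutes
with filtered colimits, there are $R\subset R'$ as in Lemma \ref{lemma:dR} and a
class $y_R\in K_0(R\otimes A)$ which maps to $y$ and vanishes in
$K_0(R'\otimes A)$. By \ref{app:weyl}, the Chern character of $y_R$ is the image
of a unique $c\in HP_0(R)$, and $c$ vanishes in $HP_0(R')$. Hence
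$\pair{\phi^\tau}{y}=\pair{S^m\phi}{c}=0$.
\end{proof}

\subsection{The algebra of differential operators}
Let $\cD_c$ be the algebra of compactly supported differential operators on
$M$. Choose a Riemannian metric and an isometric embedding of vector bundles
$TM\subset M\times\bbR^m$.

For $P\in\cD_c$ and $x\in M$, transport $P$ to a neighborhood of $0\in T_xM$ by
the exponential map, and replace its coefficients by their Taylor series. Let
the result act on $\bbR^m=T_xM\oplus(T_xM)^\perp$ through the first factor. We
obtain
\[
P_x=\sum_{\alpha,\beta}P_{\alpha\beta}(x)\,y^\beta\partial_y^\alpha\ ,\qquad
|\alpha|\leq\operatorname{ord}P\ ,
\]
and $(PQ)_x=P_xQ_x$. Each $P_{\alpha\beta}$ is smooth and compactly supported,
and it is obtained from the coefficients of $P$ by a linear differential
operator. Substitute $y=tq$ and $\partial_y=t^{-1}p$, and put
\[
\zeta(P)=\sum_{\alpha,\beta}t^{|\beta|-|\alpha|}\,P_{\alpha\beta}\otimes
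q^\beta p^\alpha\ .
\]
The exponents of $t$ are bounded below, and each occurs for finitely many
$(\alpha,\beta)$. So $\zeta$ is a homomorphism
\[
\zeta:\cD_c\to(C^\infty_c(M)\otimes A)((t))\ ,
\]
and $\zeta(f)=f\otimes1+O(t)$ for a function $f$.

For a compact Hausdorff space $T$, extend $\zeta$ linearly over $C(T)$ and put
\[
\sigma^T_\cD=\kappa\circ\spe\circ\,\zeta_*:\ K_0(\cD_c\otimes C(T))\to
K^0_c(M\times T)\ .
\]
This map is natural in $T$. We write $\sigma_\cD$ when $T$ is a point.

\begin{prop}\label{prop:D}
\begin{enumerate}
\item The map $\sigma^T_\cD$ does not depend on the choices made. On classes
which come from $K_0(C^\infty_c(M)\otimes C(T))$ it is the obvious map.
\item For every continuous cyclic cocycle $\phi$ of $C^\infty_c(M)$ of even
degree there is a cyclic cocycle $\phi^\sharp$ of $\cD_c$ which restricts to
$S^m\phi$ on $C^\infty_c(M)$ and satisfies
$\pair{\phi^\sharp}{y}=\pair{\phi}{\sigma_\cD(y)}$ for all $y\in K_0(\cD_c)$.
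\item For any bidifferential operators $D_i$, the multilinear form
$\phi^\sharp(D_0(f_0,\cdot),\dots,D_k(f_k,\cdot))$ on $C^\infty_c(M)$ is
continuous.
\end{enumerate}
\end{prop}
\begin{proof}
Enlarging $m$ does not change $\sigma^T_\cD$. After enlarging it, any two
choices of metric and embedding are joined by a smooth path. The construction
applied to that path gives a class on $M\times T\times[0,1]$, whose restrictions
to the two ends agree. The second part of (1) follows from
$\zeta(f)=f\otimes1+O(t)$ and Proposition \ref{prop:laurent}.

Let $\phi^\sharp$ be the coefficient of $t^0$ in $\zeta^*(\phi^\tau_t)$. It is a
cyclic cocycle with the required restriction. Lemma \ref{lemma:sp} and
Proposition \ref{prop:kappa} give
\[
\pair{\phi^\tau_t}{\zeta_*y}=\pair{\phi^\tau}{\spe(\zeta_*y)}
=\pair{\phi}{\sigma_\cD(y)}\ ,
\]
which proves (2). For $f_i$ supported in a fixed compact set, the operators
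$D_i(f_i,\cdot)$ have bounded order. The form in (3) is then a finite sum of
values of $\phi$ on products of differential expressions in the $f_i$.
\end{proof}

\section{The index theorem}\label{sec:index}
In this section we deduce Theorem \ref{thm:index} from Theorem \ref{thm:main}.
The latter is proved in Section \ref{sec:DQ}, independently of the present
section.

\subsection{The class of an operator}
Let $\cA$ be the algebra of formal semiclassical symbols on $T^*X$. Over a
coordinate chart its elements are series in $C^\infty(T^*X)[[\hbar]]$, with the
product
\[
a\star b=\sum_\alpha\frac{(-i\hbar)^{|\alpha|}}{\alpha!}\,
\partial_\xi^\alpha a\ \partial_x^\alpha b\ .
\]
These local algebras are glued by the transformation law of full symbols. A
partition of unity identifies $\cA$ with a star product on $T^*X$. It contains
$C^\infty(X)$ as a subalgebra. Let $\cA_c$ be the ideal of compactly supported
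elements. It carries a trace $\Tr$, given in a chart by
$(2\pi\hbar)^{-n}\int a\,dx\,d\xi$.

Put $\cQ=\cA[\hbar^{-1}]/\cA_c[\hbar^{-1}]$. To an operator with full symbol
$\sum_jp_j$, where $p_j$ is homogeneous of degree $j$, assign the series
$\sum_j\hbar^{-j}p_j$. This is a homomorphism from operators modulo smoothing
operators to $\cQ$.

Let $P:C^\infty(E)\to C^\infty(E')$ be an operator with a two-sided parametrix
$Q$, of any order. The bundles $E$ and $E'$ define projective
$\cA[\hbar^{-1}]$-modules, and $P$ identifies them over $\cQ$. By excision for
$K_0$, these data define a class
\[
[P]\in K_0(\cA_c[\hbar^{-1}])\ .
\]
If $P$ has order zero and invertible principal symbol, then $[P]$ comes from
$K_0(\cA_c)$ and reduces modulo $\hbar$ to the usual symbol class.

\begin{lemma}\label{lemma:trace}
$\ind P=\pair{\Tr}{[P]}$.
\end{lemma}
\begin{proof}
Modulo smoothing operators, write $P=\sum_i\varphi_i\,p^{(i)}(x,D)\,\psi_i$,
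where the cut-off functions $\varphi_i,\psi_i$ are supported in charts. Let
$\rho(\xi)$ vanish near $0$ and equal $1$ for $|\xi|\geq1$. Define $P_\hbar$ by
replacing $p^{(i)}(x,\xi)$ with $\rho(\hbar\xi)p^{(i)}(x,\xi)$, and define
$Q_\hbar$ from $Q$ in the same way. For each $\hbar>0$ the differences
$P_\hbar-P$ and $Q_\hbar-Q$ are smoothing. Therefore
\begin{equation}\label{eq:calderon}
\ind P=\operatorname{tr}(1-Q_\hbar P_\hbar)-\operatorname{tr}(1-P_\hbar Q_\hbar)\ .
\end{equation}

The semiclassical symbol $\rho(\xi)p^{(i)}(x,\xi/\hbar)$ differs from
$\sum_{j>-K}\hbar^{-j}\rho\,p^{(i)}_j$ by $O(\hbar^K)$ in the symbol class
$S^{-K}$, for every $K$. So $P_\hbar$ and $Q_\hbar$ have formal symbols $a$ and
$b$ over $\cA[\hbar^{-1}]$, which lift the images of $P$ and $Q$ over $\cQ$. The
series $1-b\star a$ and $1-a\star b$ have compact support. A semiclassical
operator whose symbol is $O(\hbar^K)$ in $S^{-K}$ has trace norm
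$O(\hbar^{K-n})$ for large $K$. By the composition formula (\cite{Z}, Chapters 9
and 14), the right hand side of \eqref{eq:calderon} therefore has the asymptotic
expansion
\[
\Tr(1-b\star a)-\Tr(1-a\star b)=\pair{\Tr}{[P]}\ .
\]
The left hand side does not depend on $\hbar$.
\end{proof}

\subsection{The class of a complex}
Let $E^\bullet$ be elliptic. Replacing $h$ by $hdh$, we may assume that $h^2$ is
smoothing. Then
\[
P=d+h:\ C^\infty(E^{even})\to C^\infty(E^{odd})
\]
has the parametrix $d+h$. Put $[E^\bullet]=[P]$. This is the usual relative
class of a complex which is contractible over $\cQ$. Another choice of $h$
changes $P$ by an automorphism which is trivial in $K_1(\cQ)$, so the class does
not depend on $h$.

\begin{lemma}\label{lemma:euler}
The cohomology of $E^\bullet$ is finite dimensional, and
$\chi(E^\bullet)=\ind P$.
\end{lemma}
\begin{proof}
The operator $dh+hd$ commutes with $d$ and differs from $1$ by a smoothing
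operator. Let $\Pi$ be the Riesz projector onto its generalized kernel. Let $G$
be its inverse on $\ker\Pi$, extended by zero on the image of $\Pi$. Then $\Pi$
has finite rank, $\Pi$ and $G-1$ are smoothing, and both commute with $d$.
Replace $h$ by $Gh$. This does not change $\ind P$, and now $dh+hd=1-\Pi$. Hence
the cohomology is finite dimensional and $\chi(E^\bullet)=\Str\Pi$. On the other
hand
\[
\ind P=\Str\left(1-(d+h)^2\right)=\Str(\Pi-h^2)=\Str\Pi\ ,
\]
since $h^2$ lowers the degree by two.
\end{proof}

\subsection{Proof of Theorem \ref{thm:index}}
Define $\sigma(E^\bullet)=\sigma([E^\bullet])$, where $\sigma$ is the map of
\ref{sub:symbol}.

Suppose first that the principal symbol complex is exact for some weights. On
each weighted summand let $\Lambda=(1+\nabla^*\nabla)^{1/2}$. Its image over
$\cQ$ has the form $\hbar^{-1}(|\xi|+O(\hbar))$, and so lifts to an automorphism
over $\cA[\hbar^{-1}]$. Conjugating $d$ by powers of $\Lambda$ therefore does not
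change $[E^\bullet]$. After such a conjugation $d$ has order zero and exact
principal symbol complex, so $h$ can be taken of order zero. Then $[E^\bullet]$
comes from $K_0(\cA_c)$, and $\sigma(E^\bullet)$ is the class of the principal
symbol complex by Proposition \ref{prop:symbol}.

In general, choose an operator $P_0$ of order zero whose principal symbol is
invertible and represents $\sigma(E^\bullet)$. The classes $[E^\bullet]$ and
$[P_0]$ have the same image under $\sigma$. Lemmas \ref{lemma:trace} and
\ref{lemma:euler}, and Theorem \ref{thm:main} for the cocycle $\Tr$, give
\[
\chi(E^\bullet)=\pair{\Tr}{[E^\bullet]}=\pair{\Tr}{[P_0]}=\ind P_0\ .
\]
The Atiyah-Singer theorem for $P_0$ completes the proof. \qed

\section{Deformation quantization}\label{sec:DQ}
\subsection{Star products and their cocycles}
A {\em star product} on $M$ is an associative product
\[
f\star g=fg+\sum_{k\geq1}\hbar^kC_k(f,g)
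\]
on $\cA=C^\infty(M)[[\hbar]]$, with unit $1$, in which the $C_k$ are
bidifferential operators. We assume nothing about the underlying Poisson
structure. Let $\cA_c$ be the ideal of series whose coefficients are supported
in a common compact set. Reduction modulo $\hbar$ gives an isomorphism
$K_0(\cA_c)\cong K^0_c(M)$, by lifting of idempotents. Denote by
\[
\iota:K^0_c(M)\cong K_0(\cA_c)\to K_0(\cA_c[\hbar^{-1}])
\]
the resulting map.

A {\em cyclic cochain of $\cA$} is a series $\psi=\sum_{i\geq i_0}\hbar^i\psi_i$,
where the $\psi_i$ are continuous cyclic cochains of $C^\infty_c(M)$ of one and
the same degree. It extends to a $\bbC((\hbar))$-multilinear form on
$\cA_c[\hbar^{-1}]$. It is a {\em cocycle} if $b_\star\psi=0$, where $b_\star$ is
the Hochschild differential of the star product. The operators $b_\star$ and $S$
preserve this class of series. Cocycles of even degree pair with
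$K_0(\cA_c[\hbar^{-1}])$, with values in $\bbC((\hbar))$.

\subsection{The symbol of a class with poles}\label{sub:symbol}
Left multiplication $L(f)=f+\sum_k\hbar^kC_k(f,\cdot)$ defines a homomorphism
\[
L:\cA_c[\hbar^{-1}]\to\cD_c((\hbar))\ ,
\]
which maps $\cA_c$ into $\cD_c[[\hbar]]$. Define the {\em symbol} by
\[
\sigma=\sigma_\cD\circ\spe\circ L_*:\ K_0(\cA_c[\hbar^{-1}])\to K^0_c(M)\ .
\]

\begin{prop}\label{prop:symbol}
We have $\sigma\circ\iota=\operatorname{id}$. The map $\sigma$ is invariant under
equivalences of star products.
\end{prop}
\begin{proof}
For a class $x$ over $\cA_c$, Proposition \ref{prop:laurent} shows that
$\spe(L_*x)$ is the image of $x\vert_{\hbar=0}$ in $K_0(\cD_c)$. Now apply
Proposition \ref{prop:D}(1). An equivalence is a series $1+O(\hbar)$ of
differential operators. It changes $L$ by conjugation with a unit of a ring
which contains $\cD_c((\hbar))$ as an ideal, and such a conjugation acts
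trivially on $K_0$.
\end{proof}

The map $\iota$ need not be onto. To see this, regard $\hbar$ as the coordinate
on the unit circle and put
\[
\widetilde\sigma(x)=\sigma^{S^1}_\cD(\ell(L_*x))\in K^0_c(M\times S^1)\ .
\]
Here $\ell(L_*x)$ may be replaced by any lift of $L_*x$ to
$K_0(\cD_c[\hbar,\hbar^{-1}])$. Indeed, by Proposition \ref{prop:laurent} the
difference of two lifts gives a class which extends over the unit disc and
vanishes at its center.

\begin{prop}\label{prop:new}
If $M$ is compact and $H^1(M;\bbZ)\neq0$, then $\iota$ is not surjective.
\end{prop}
\begin{proof}
Let $(n_{ij})$ be an integral \v Cech cocycle on a finite cover $\{U_i\}$ which
represents a class $\nu\neq0$. Let $\{\rho_i\}$ be a subordinate partition of
unity. Choose $g_i\in C^\infty_c(U_i)$ equal to $1$ near the support of
$\rho_i$. The matrices
\[
e=(\hbar^{n_{ij}}g_i\star\rho_j)\ ,\qquad e'=(\hbar^{n_{ij}}g_i\rho_j)
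\]
are idempotents over $\cA[\hbar^{-1}]$ and $C^\infty(M)[\hbar,\hbar^{-1}]$
respectively. For $u=(\hbar^{n_{ij}}L(g_i)\rho_j)$ and
$v=(\hbar^{n_{ij}}g_iL(\rho_j))$ we have $uv=L(e)$ and $vu=e'$. Hence
$\widetilde\sigma([e])$ is the line bundle on $M\times S^1$ with transition
functions $\hbar^{n_{ij}}$. Its first Chern class is the product of $\nu$ with a
generator of $H^1(S^1;\bbZ)$. On the image of $\iota$, however,
$\widetilde\sigma$ takes values in classes pulled back from $M$.
\end{proof}

\subsection{The Riemann-Roch theorem for classes with poles}
For a continuous cyclic cocycle $\phi$ of $C^\infty_c(M)$ of even degree, put
\[
\widehat\phi=L^*(\phi^\sharp_\hbar)\ .
\]
By Proposition \ref{prop:D}, this is a cyclic cocycle of $\cA$ without poles, of
degree $\deg\phi+2m$, and $\widehat\phi\equiv S^m\phi$ modulo $\hbar$. By Lemma
\ref{lemma:sp} and Proposition \ref{prop:D}(2),
\begin{equation}\label{eq:hat}
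\pair{\widehat\phi}{x}=\pair{\phi^\sharp}{\spe(L_*x)}=\pair{\phi}{\sigma(x)}
\qquad\text{for all }x\in K_0(\cA_c[\hbar^{-1}])\ .
\end{equation}

\begin{lemma}\label{lemma:expand}
Let $\psi$ be a cyclic cocycle of $\cA$ without poles, of even degree
$k\geq\dim M+2m$. There are continuous cyclic cocycles $\phi_i$ of degree $k-2m$
and continuous cyclic cochains $\gamma_i$ of degree $k-1$ of $C^\infty_c(M)$ such
that
\[
\psi=\sum_{i\geq0}\hbar^i\left(\widehat\phi_i+b_\star\gamma_i\right)\ .
\]
\end{lemma}
\begin{proof}
The reduction of $\psi$ modulo $\hbar$ is a continuous cyclic $k$-cocycle of
$C^\infty_c(M)$. By \ref{app:smooth} and the bound on $k$, it has the form
$S^m\phi_0+b\gamma_0$. Then $\hbar^{-1}(\psi-\widehat\phi_0-b_\star\gamma_0)$ is
again a cyclic cocycle of $\cA$ of degree $k$ without poles. Repeat the
argument.
\end{proof}

\begin{thm}\label{thm:main}
Let $\cA$ be any star product on a manifold $M$. For every
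$x\in K_0(\cA_c[\hbar^{-1}])$ and every cyclic cocycle $\psi$ of $\cA$ of even
degree,
\[
\pair{\psi}{x}=\pair{\psi}{\iota(\sigma(x))}\ .
\]
\end{thm}
\begin{proof}
Multiplying $\psi$ by a power of $\hbar$ and applying a power of $S$, we may
assume that Lemma \ref{lemma:expand} applies. Represent $x$ by idempotents whose
poles have order at most $r$. On these idempotents the $i$-th term of the
expansion takes values in $\hbar^{i-r(k+1)}\bbC[[\hbar]]$. Since $k$ does not
depend on $i$, the expansion may be evaluated term by term. Coboundaries
contribute nothing, so \eqref{eq:hat} gives
\[
\pair{\psi}{x}=\sum_{i\geq0}\hbar^i\pair{\phi_i}{\sigma(x)}\ .
\]
The same formula holds for $\iota(\sigma(x))$, which has the same symbol as $x$
by Proposition \ref{prop:symbol}.
\end{proof}

Consequently, any formula for the pairing of a cyclic cocycle with classes
without poles, in terms of their symbols, holds for classes with poles as well.
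This applies to the index formulas for traces on Poisson manifolds in \cite{TT}
and \cite{DR}. We record the symplectic case.

Let $M$ be symplectic, and let $\theta$ be the characteristic class of $\cA$. Let
$\mu_\cA$ denote the Chern character followed by the periodic trace density map
(\cite{NT1}, \cite{NT2}, \cite{BNT}, \cite{PPT}). We normalize it so that the
algebraic index theorem reads
$\mu_\cA(\iota(v))=ch(v)\smile\widehat A(TM)\smile e^\theta$.

\begin{cor}
The diagram
\[
\begin{CD}
K_0(\cA_c[\hbar^{-1}]) @>{\sigma}>> K^0_c(M)\\
@V{\mu_\cA}VV @VV{ch}V\\
H^{even}_c(M;\bbC)((\hbar)) @<{\smile\widehat A(TM)\smile e^\theta}<<
H^{even}_c(M;\bbC)
\end{CD}
\]
commutes. In particular, \eqref{eq:AIT} holds for all classes with poles.
\end{cor}
\begin{proof}
The trace density map has finitely many components, each a series of
multidifferential operators \cite{PPT}. Its integral against a closed form is
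therefore represented by a cyclic cocycle of $\cA$ (see \ref{app:pair}). By
Theorem \ref{thm:main} and Poincar\'e duality,
$\mu_\cA(x)=\mu_\cA(\iota(\sigma(x)))$.
\end{proof}

\section{Appendix: Review of cyclic cohomology and $K$-theory}\label{sec:app}
Here we fix conventions and state the known results used above.

\subsection{The pairing with $K$-theory}\label{app:pair}
We follow \cite{Co}. A cyclic $k$-cochain of an algebra $B$ is a multilinear form
with $\phi(a_1,\dots,a_k,a_0)=(-1)^k\phi(a_0,\dots,a_k)$. It is extended to the
unitalization by letting it vanish when an argument is the adjoined unit. A
cocycle of even degree pairs with $K_0(B)$ by
\[
\pair{\phi}{[e]}=c_k\,(\phi\#\operatorname{tr})(e,\dots,e)\ .
\]
The constants $c_k$ are chosen so that the pairing is invariant under the
periodicity operator $S$. The pairing vanishes on coboundaries, factors through
the Chern character in $HP_0$, and is constant along differentiable families of
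idempotents.

A cocycle of the $(b,B)$-bicomplex with finitely many components is cohomologous
to a cyclic cocycle. The latter is obtained from it by finitely many applications
of multiplications and cyclic permutations.

Cyclic cocycles $\phi$ of $B$ and $\tau$ of $A$ have a cup product $\phi\#\tau$
on $B\otimes A$. Its value on elementary tensors is a finite sum of products of a
value of $\phi$ and a value of $\tau$, each taken on products of the given
entries. If $A$ is unital and $\tau$ has degree $2m$, its restriction to
$B\otimes1$ is a non-zero constant times $\tau(1,\dots,1)S^m\phi$.

\subsection{Smooth functions}\label{app:smooth}
A $k$-cochain of $C^\infty_c(M)$ is {\em continuous} if it is given by a
distribution on $M^{k+1}$. A closed current $C$ of dimension $j$ defines the
cyclic cocycle $\phi_C=\int_Cf_0\,df_1\cdots df_j$. Every continuous cyclic
$k$-cocycle differs by a continuous cyclic coboundary from a sum
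$\sum_iS^i\phi_{C_i}$, with $C_i$ closed of dimension $k-2i$. This is Connes'
theorem (\cite{Co}, Part II, Theorem 46; see \cite{BN} for compact supports).

\subsection{The Weyl algebra}\label{app:weyl}
The Hochschild homology of $A=A_m$ is one-dimensional and lies in degree $2m$,
and the unit induces an isomorphism $HP_\bullet(\bbC)\cong HP_\bullet(A)$
(\cite{FT2}, \cite{Bl}). Thus the mixed complex of $A$ is equivalent to
$\bbC[2m]$, and the unit corresponds to a non-zero multiple of the $m$-th power
of the periodicity map. In particular there is a cyclic $2m$-cocycle $\tau$ with
$\tau(1,\dots,1)\neq0$. By the K\"unneth theorem for mixed complexes \cite{Ka},
the map $HP_0(R)\to HP_0(R\otimes A)$ is an isomorphism for every unital algebra
$R$.

\subsection{Finitely generated commutative algebras}\label{app:FT}
Let $R=P/I$ with $P$ a polynomial ring, and let $V$ be the zero set of $I$. By
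invariance under nilpotent extensions, the periodic cyclic complex of $R$ is
quasi-isomorphic to the inverse limit of those of the $P/I^k$. The map
$\mu(f_0\otimes\dots\otimes f_j)=\frac1{j!}f_0\,df_1\cdots df_j$ sends this limit
to the $I$-adic completion of the de Rham complex of $P$. The analytic
counterpart $\widehat\Omega^\bullet$ of that completion is a resolution of the
constant sheaf on $V$ (\cite{H}, Chapter IV). The resulting map
$HP_0(R)\to H^{even}(V;\bbC)$ is a natural isomorphism (\cite{FT1}, \cite{E}).

\subsection{The vanishing theorem of Corti\~nas and Thom}
\begin{thm}[\cite{CT}, Theorem 1.4]\label{thm:CT}
Let $F$ be a functor from commutative $\bbC$-algebras to spectra which preserves
finite products up to homotopy. Suppose that $F$ satisfies excision on
commutative $C^*$-algebras, that its homotopy groups commute with filtered
colimits, and that they vanish on coordinate rings of smooth affine varieties.
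Then they vanish on every commutative $C^*$-algebra.
\end{thm}

\end{document}
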